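\documentclass[11pt]{article}
\usepackage{parskip}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand\EE{\mathsf{E}}
\newcommand\PP{\mathsf{P}}
\newcommand\eps{\varepsilon}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\br[1]{\langle #1\rangle}

\title{Birth and Death Processes on Random Trees:\\
Critical Exponents and Scaling Laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A random tree gains leaves at rate $\lambda$ per vertex and loses each
leaf at rate $\mu$. Fayolle, Krikun and Lasgouttes showed that it is
ergodic for $\rho=\lambda/\mu\le e^{-1}$ and transient otherwise. We
find the exact behaviour at this transition. Let $a=0.39526\ldots$ solve
$\Gamma(1-2a)=2\Gamma(1-a)^2$, and let $\gamma=(1+a)/(2a)=1.7649\ldots$
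As $\rho\downarrow e^{-1}$, the probability that a vertex lives forever
is asymptotic to a constant times $(\rho-e^{-1})^\gamma$. We also obtain
asymptotic equivalents for the critical lifetime tail, the spectral gap
and the speed of the height, with exponents $1+a$, $1/(2a)$ and
$\gamma-1$. The results on lifetimes and on the gap hold on $d$-ary
trees as well. For Puha's uniform model on any homogeneous tree of
degree at least three, the survival probability has critical exponent
$1+\gamma$.
\end{abstract}

\section{Introduction and model description}

For some random trees with insertions and deletions, the location of the
phase transition is known explicitly, while the behaviour near it is
not. This is the case for the model of Fayolle, Krikun and
Lasgouttes~\cite{FKL}, and for its counterpart of bounded degree studied
by Puha~\cite{PUH1} and Liggett~\cite{LIG}. We treat the two together.

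Fix $d\in\{2,3,\ldots,\infty\}$. The Markov chain $G=\{G(t),t\ge0\}$
takes its values among finite rooted trees. It starts from the tree $o$
reduced to the root and has the following transitions.
\begin{itemize}
\item \textbf{Adjunction.} If $d=\infty$, each vertex acquires new
children at rate $\lambda$. If $d<\infty$, each vertex has $d$ slots,
and each empty slot receives a child at rate $\lambda/d$.
\item \textbf{Deletion.} Each childless vertex other than the root
disappears at rate $\mu$.
\end{itemize}
The model of~\cite{FKL} is the case $d=\infty$. We choose the unit of
time so that $\mu=1$ and $\lambda=\rho$.

While the root is childless, it receives marks at rate $1$. These are
the \emph{$\mu$-events} of~\cite{FKL}, and they do not affect the
dynamics. The time $\tau\le\infty$ of the first one has the law of the
lifetime of any other vertex. Put
\[
p(t)=\PP\{\tau\le t\},\qquad q=1-p,\qquad \ell=\PP\{\tau<\infty\}.
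\]
We also set
\[
\psi(x)=1-\frac xd,\quad \varphi=\psi^d,\quad \chi=\psi(1),\quad
\rho_c=\chi^{d-1},\quad \eps=\chi\Bigl(\frac{\rho}{\rho_c}-1\Bigr).
\]
For $d=\infty$ these read $\psi=\chi=1$, $\varphi(x)=e^{-x}$,
$\rho_c=e^{-1}$ and $\eps=e\rho-1$. The ratio
$\Gamma(1-a)^2/\Gamma(1-2a)$ decreases from $1$ to $0$ on $(0,1/2)$, so
we can define $a$ and $\gamma$ by
\begin{equation}\label{DEFA}
\frac{\Gamma(1-a)^2}{\Gamma(1-2a)}=\frac12,\quad 0<a<\frac12,
\qquad \gamma=\frac{1+a}{2a}.
\end{equation}
The letters $c,C$ denote positive constants that depend only on $d$ and
may change from line to line.

\subsection{Organization of the paper, results and related studies}

Section~\ref{MAIN} contains the main result, theorem~\ref{TH}. It gives
asymptotic equivalents for $\PP\{\tau>t\}$ at $\rho_c$, for the spectral
gap as $\rho\uparrow\rho_c$, and for $1-\ell$ as $\rho\downarrow\rho_c$.
Section~\ref{HEIGHT} does the same for the speed of the height when
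$d=\infty$. Section~\ref{UNROOTED} finds, up to constant factors, the
survival probability of the model in which the root can also die.

The classification for $d=\infty$ is~\cite[theorem 2.1]{FKL}. For
$\rho>e^{-1}$, that theorem also gives $x\le\ell\le\min(1,1/\rho)$,
where $xe^x=1/\rho$. Near the transition, this amounts to
$0<1-\ell=O(\eps)$. For finite $d$, the critical value was found
in~\cite{PUH1} for $d=2$ and in~\cite{LIG} in general. The closest work
on exponents is that of Puha~\cite{PUH2}. By the Dirichlet and Thomson
principles, she placed the survival exponent of the unrooted binary
model, if it exists, between $5/2$ and $1+\sqrt{13}/2=2.802\ldots$ We
show that it exists and equals $2.7649\ldots$ for every finite $d$.

The numbers $a$ and $\gamma$ are well known in the physics of glasses.
For finite $d$, equation~(\ref{VOLT}) below turns out to be the
schematic mode-coupling equation
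\begin{equation}\label{MCT}
u'(t)+\frac\rho d\,u(t)+\int_0^t u(t-y)^d\,u'(y)\,dy=0,\qquad u(0)=1,
\end{equation}
which goes back to~\cite{LEU,BGS}. For $d=\infty$, it is of the type
considered in~\cite{GSC}. Relation~(\ref{DEFA}), the time scale
$|\eps|^{-1/(2a)}$ and the scaling equation~(\ref{BETA}) come from that
literature, where they are derived by formal asymptotic expansions; see
\cite{GOT} and, for $d=2$, \cite{IS}. Existence, uniqueness and complete
monotonicity for~(\ref{MCT}) are proved in~\cite{GSJ}, but we know of no
earlier proof of the power laws. Ours rests on a maximum principle and
on a moment inequality (lemma~\ref{MOM}).

\section{The birth and death process near $\rho_c$}\label{MAIN}

Let $X(t)$ be the number of children of the root, and put
\[
A(t)=\EE X(t),\qquad f=1-A,\qquad u=\psi(A),\qquad m=\varphi(A).
\]
We write $\star$ for convolution, $F^*$ for the Laplace transform of
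$F$, and $[F](s)=sF^*(s)$. The chain $G$ is irreducible and
non-explosive. It is reversible for the weights $(\rho/d)^{|T|-1}$ when
$d<\infty$, and for the weights $\rho^{|T|-1}/|\Aut T|$ on unordered
trees when $d=\infty$. Here $|T|$ is the number of vertices of $T$.

The system in the first lemma is that of~\cite[lemma 2.1]{FKL} when
$d=\infty$.

\begin{lemma}\label{SYS}
We have $m(t)=\PP\{X(t)=0\}$ and
\begin{equation}\label{REN}
m=p'+m\star p',\qquad A=\rho\, q\star u.
\end{equation}
Consequently,
\begin{gather}
A'+A'\star m=\rho u,\label{VOLT}\\
\rho q^*=\frac{[A]}{\psi([A])}=\frac1\chi-\frac{[f]}{\chi\,\psi([A])}.
\label{LAP}
\end{gather}
The functions $p'$ and $A'$ are positive and completely monotone. In
particular, $f$ and $m$ are convex and decreasing.
\end{lemma}

\begin{proof}
For $d<\infty$, the slots of the root evolve independently, and each is
empty at time $t$ with probability $u(t)$. For $d=\infty$, $X(t)$ is a
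Poisson variable. This identifies $m$. The $\mu$-events form a renewal
process with renewal density $m$. Children of the root are born at mean
rate $\rho u$ and have independent lifetimes. These two facts
give~(\ref{REN}). Taking transforms, we get $[q](1+m^*)=1$ and
$[A]=\rho q^*\psi([A])$, whence (\ref{VOLT}) and~(\ref{LAP}).

The function $p'$ is the return probability to $o$ of the chain killed
at $\tau$. For $d<\infty$, $u$ is the return probability of one slot to
the empty state. These chains are reversible, so both functions are
completely monotone by the spectral theorem. Finally, $A'$ equals
$\rho q$ if $d=\infty$ and $-d\,u'$ otherwise, and $A'(0)=\rho$.
\end{proof}

Let $\Delta_t=\{(y,z)\in(0,t)^2:y+z>t\}$. We shall work with the
symmetric bilinear form
\begin{equation}\label{DEFQ}
\begin{split}
Q(F_1,F_2)(t)&=\iint_{\Delta_t}F_1'(y)F_2'(z)\,dy\,dz\\
&=\int_0^t\bigl(F_1(y)-F_1(t)\bigr)\bigl(-F_2'(t-y)\bigr)\,dy.
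\end{split}
\end{equation}
For $F(t)=t^{-a}$, a beta integral and~(\ref{DEFA}) give
\begin{equation}\label{POWER}
Q(F,F)=F^2-(F\star F)'=F^2/2.
\end{equation}
On $\Delta_t$, one of the two variables exceeds $t/2$. Hence, for convex
non-increasing $F$,
\begin{equation}\label{QUP}
Q(F,F)(t)\le 2|F'(t/2)|\int_0^t z|F'(z)|\,dz.
\end{equation}

Equation~(\ref{VOLT}) can now be written as
\begin{equation}\label{KEY}
\rho\psi(A)-A\varphi(A)=A'+Q(f,m).
\end{equation}
The right-hand side is positive, so $A$ never reaches a root of
$x\varphi(x)/\psi(x)=\rho$. If $A(\infty)<d$, dominated convergence
in~(\ref{VOLT}) shows that $A(\infty)$ is such a root. The function
$x\varphi/\psi$ increases on $[0,1]$ to the value $\rho_c$, and then
decreases. Thus $A(\infty)=d$ for $\rho>\rho_c$. For $\rho\le\rho_c$,
$A(\infty)$ is the smallest root $r\le1$, and $G$ is ergodic because
$m(\infty)>0$.

Since $\varphi(1)=\chi\rho_c$ and $-\varphi'(1)=\varphi''(1)=\rho_c$,
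expanding~(\ref{KEY}) gives, at any time $t$ with $|f(t)|\le1$,
\begin{equation}\label{EXP}
\eps+\frac{f^2}2+O\bigl(|\eps f|+|f|^3\bigr)
=\frac{|f'|}{\rho_c}+\iint_{\Delta_t}\omega(f(z))f'(y)f'(z)\,dy\,dz.
\end{equation}
Here $\omega(x)=-\varphi'(1-x)/\rho_c$ is bounded and continuous on
$(1-d,1]$, and $1\le\omega(x)\le1+Cx$ on $[0,1]$.

\begin{theorem}\label{TH}
There are constants $B,K\in(0,\infty)$, independent of $d$, and a
constant $t_0=t_0(d)\in(0,\infty)$, with the following properties.
\begin{itemize}
\item[(A)] If $\rho=\rho_c$, then as $t\to\infty$,
\[
1-\EE X(t)\sim(t/t_0)^{-a},\qquad
\PP\{\tau>t\}\sim\frac{a\,t_0^a}{\chi^2\rho_c}\,t^{-1-a}.
\]
\item[(B)] If $\rho<\rho_c$, the spectral gap $\kappa$ of $G$ is
positive and equals $-\lim_{t\to\infty} t^{-1}\log\PP\{\tau>t\}$. As
$\rho\uparrow\rho_c$,
\[
\kappa\sim\frac{K}{t_0}\,|\eps|^{1/(2a)}.
\]
\item[(C)] As $\rho\downarrow\rho_c$,
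\[
1-\ell\sim\frac{B}{\chi^2\rho_c\,t_0}\,\eps^{\gamma}.
\]
\end{itemize}
\end{theorem}

The proof occupies the next four subsections. The constants $K$ and $B$
are identified in (\ref{DEFK}) and~(\ref{DEFB}).

\subsection{Criticality}

In this subsection $\rho=\rho_c$, so that $f$ decreases from $1$ to $0$.

\begin{lemma}\label{CRUDE}
For $0<y\le t$,
\begin{equation}\label{DOUB}
f(y)\le C(t/y)^{4/5}f(t),\qquad |f'(t)|\le Cf(t)/t.
\end{equation}
Moreover, for some $\eta\in(0,1/10]$,
$Q(f,f)(t)=f(t)^2\bigl(\frac12+O(t^{-\eta})\bigr)$ as $t\to\infty$.
\end{lemma}

\begin{proof}
Since $(t/2,t)^2\subset\Delta_t$, equation~(\ref{EXP}) gives
\[
\bigl(f(t/2)-f(t)\bigr)^2\le Q(f,f)(t)\le\bigl(\tfrac12+o(1)\bigr)f(t)^2.
\]
As $1+2^{-1/2}<2^{4/5}$, iteration yields the first bound
in~(\ref{DOUB}). The second follows from the convexity inequality
$|f'(t)|\le2f(t/2)/t$. In particular, $f(t)\ge ct^{-4/5}$ for $t\ge1$,
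and $\int_0^tz|f'(z)|dz\le\int_0^tf\le Ctf(t)$.

By (\ref{EXP}) and~(\ref{QUP}), for large $t$,
\[
f(t)^2\le C|f'(t)|+Ctf(t)|f'(t/2)|\le Ctf(t)|f'(t/2)|.
\]
Thus $t|f'(t/2)|\ge cf(t/2)$, and therefore $f(t)\le Ct^{-c}$.

We now bound the error terms in~(\ref{EXP}). We have
$f^3\le Ct^{-c}f^2$ and $|f'|\le Ct^{-1/5}f^2$. Splitting the double
integral at $z=t^{1/10}$, we see that replacing $\omega$ by $1$ changes
it by at most
\[
Cf(t^{1/10})\,Q(f,f)(t)+Ct^{1/10}|f'(t/2)|
\le C\bigl(t^{-c/10}+t^{-1/10}\bigr)f(t)^2.\qedhere
\]
\end{proof}

Put $Z(t)=t^af(t)$. Fix $t$ and let $F(y)=Z(t)y^{-a}$, so that
$F(t)=f(t)$. By~(\ref{POWER}),
$Q(f,f)(t)-f(t)^2/2=Q(f-F,f+F)(t)$. Dividing by $f(t)^2$ and using
lemma~\ref{CRUDE}, we obtain
\begin{equation}\label{MEAN}
\int_0^1\Bigl(\frac{Z(tz)}{Z(t)}-1\Bigr)w_t(z)\,dz=O(t^{-\eta}),
\end{equation}
where
\[
w_t(z)=z^{-a}\Bigl(\frac{t|f'(t-tz)|}{f(t)}+a(1-z)^{-1-a}\Bigr).
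\]
By~(\ref{DOUB}),
\begin{equation}\label{WB}
a\le w_t(z)\le Cz^{-a}(1-z)^{-9/5}.
\end{equation}
We deduce in three steps that $Z$ has a positive finite limit.

\paragraph{(a) $Z$ is bounded above and away from zero on $[1,\infty)$.}
Let $\theta(t)=t^{-\eta/2}$. Suppose $Z$ is unbounded. Then there are
arbitrarily large $t$, with $Z(t)\ge1$, at which $Ze^{\theta}$ attains
its maximum over $[1,t]$. Since $Z\le1$ on $[0,1]$, the integrand
in~(\ref{MEAN}) is then non-positive. It is at most $-c\theta(t)$ on
$[1/4,1/2]$, which contradicts~(\ref{MEAN}).

Suppose $\liminf Z=0$. Then there are arbitrarily large $t$ at which
$Ze^{-\theta}$ attains its minimum over $[1,t]$. The integrand is
non-negative on $[1/t,1]$ and at least $c\theta(t)$ on $[1/4,1/2]$. The
integral is therefore at least $c\theta(t)-Ct^{a-1}$, which is again a
contradiction.

It follows from~(\ref{DOUB}) that $|Z'(t)|\le C/t$, and hence that
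$|Z(tz)-Z(t)|\le C(1-z)$.

\paragraph{(b) $Z$ is close to $M=\limsup Z$ on long intervals.}
Choose $t_n\to\infty$ with $Z(t_n)\to M$. At $t=t_n$, the positive part
of the integrand in~(\ref{MEAN}) tends to $0$ pointwise, and it is at
most $Cz^{-a}(1-z)^{-4/5}$. Its integral thus tends to $0$, and
by~(\ref{MEAN}) so does that of the negative part. As $w_t\ge a$, we get
$Z(t_n\,\cdot)\to M$ in $L^1(0,1)$. By equicontinuity, the convergence
is uniform on $[z_0,1]$ for every $z_0>0$.

\paragraph{(c) $Z$ stays close to $M$ afterwards.}
Fix $\alpha>0$ and $z_0\in(0,1/4)$. Take $n$ so large that
$Z\ge M-\alpha$ on $[z_0t_n,t_n]$, and now put
$\theta(t)=\alpha(t_n/t)^\eta$. Suppose there is a first $t>t_n$ with
$Z(t)=M-3\alpha+\theta(t)$. Then
\[
Z(y)-Z(t)\ge
\begin{cases}
\alpha, & z_0t_n\le y\le t_n,\\
\theta(y)-\theta(t), & t_n\le y\le t.
\end{cases}
\]
So the integrand in~(\ref{MEAN}) is non-negative for $z\ge z_0t_n/t$,
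and at least $c\theta(t)$ on $[1/4,1/2]$. With~(\ref{WB}), this gives
\[
c\alpha(t_n/t)^\eta\le C(z_0t_n/t)^{1-a}+Ct^{-\eta}.
\]
Hence $c\alpha\le Cz_0^{1-a}+Ct_n^{-\eta}$, which is false if we choose
first $z_0$ small and then $n$ large. Therefore
$\liminf Z\ge M-3\alpha$, and $Z(t)\to M$.

This is the first assertion of (A), with $t_0=M^{1/a}$. By~(\ref{LAP}),
$\EE\tau=1/(\chi\rho_c)$, and the function $\bar q(t)=\int_t^\infty q$
satisfies
\[
\rho_c[\bar q](s)=\rho_c\bigl(\EE\tau-q^*(s)\bigr)
\sim\chi^{-2}\,\Gamma(1-a)(t_0s)^a,\qquad s\to0.
\]
Both $\bar q$ and $q$ are monotone. Karamata's Tauberian theorem and the
monotone density theorem \cite[\S1.7]{BGT} show that
$\rho_c\bar q(t)\sim\chi^{-2}(t/t_0)^{-a}$, and that this relation may
be differentiated. Point (A) is proved. \qed

\subsection{The scaling window}

Write $f_c$ for the function $f$ at $\rho=\rho_c$. We first compare $f$
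with $f_c$.

\begin{lemma}\label{COMP}
Whenever $f(t)\ge0$,
\[
|f(t)-f_c(t)|\le C\min\bigl(|\eps|^{1/2},\,|\eps|/f_c(t)\bigr).
\]
\end{lemma}

\begin{proof}
We may assume $f(t)\ne f_c(t)$. Label the two systems $1$ and $2$, so
that $f_2(t)<f_1(t)$. Let $t'\in(0,t]$ be a point at which $m_2/m_1$
attains its minimum $\xi<1$ over $[0,t]$. Read $\xi^{1/d}$ as $1$ when
$d=\infty$.

Both $m_2-\xi m_1$ and $f_2-\xi^{1/d}f_1$ attain their minimum over
$[0,t']$ at $t'$. Indeed, the latter function is
$d\,(u_2-\xi^{1/d}u_1)$ plus a constant if $d<\infty$, and
$\log(m_2/m_1)$ if $d=\infty$. By~(\ref{DEFQ}) and the symmetry of $Q$,
we have at time $t'$
\[
A_2'\ge\xi^{1/d}A_1'\ge\xi^{1+1/d}A_1',\qquad
Q(f_2,m_2)\ge\xi^{1/d}Q(f_1,m_2)\ge\xi^{1+1/d}Q(f_1,m_1).
\]
At that time, $\xi^{1+1/d}=u_2m_2/(u_1m_1)$. Dividing~(\ref{KEY}) by
$um$ therefore gives
\[
V_{\rho_2}(A_2(t'))\ge V_{\rho_1}(A_1(t')),\qquad\text{where }
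V_\rho(x)=\frac{\rho}{\varphi(x)}-\frac{x}{\psi(x)}.
\]
On $[0,1]$ we have $|V_\rho-V_{\rho_c}|\le C|\eps|$ and
\[
V_{\rho_c}'(x)=\psi(x)^{-2}\Bigl(\frac{\rho_c\psi(x)}{\varphi(x)}-1\Bigr)
\le-c(1-x).
\]
Hence $f_1(t')^2-f_2(t')^2\le C|\eps|$. Since $0\le f_2(t')<f_1(t')$ and
$f_1(t')\ge f_c(t)$, the difference $(f_1-f_2)(t')$ obeys the required
bound. Finally, $\log\varphi$ is bi-Lipschitz on $[0,1]$, so that
$(f_1-f_2)(t)\le C\log(1/\xi)\le C(f_1-f_2)(t')$.
\end{proof}

For $\eps\ne0$, define
\[
t_\eps=t_0|\eps|^{-1/(2a)},\qquad g_\eps(t)=|\eps|^{-1/2}f(t_\eps t).
\]

\begin{lemma}\label{SCAL}
For each sign, there is a unique convex non-increasing function $g_\pm$
on $(0,\infty)$ such that
\begin{equation}\label{BETA}
Q(g_\pm,g_\pm)=\tfrac12g_\pm^2\pm1,\qquad
g_\pm(t)=t^{-a}+O(t^a)\ \text{ as }t\to0.
\end{equation}
As $\eps\to0^\pm$, $g_\eps\to g_\pm$ locally uniformly, and
$|g_\eps(t)|\le C(t^{-a}+t)$ for all $t>0$. Moreover,
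$g_+(\infty)=-\infty$ and $g_-(\infty)=\sqrt2$.
\end{lemma}

\begin{proof}
\emph{Existence.} By (A), $\bar g_\eps(t)=|\eps|^{-1/2}f_c(t_\eps t)$
tends to $t^{-a}$ and is at most $Ct^{-a}$. By lemma~\ref{COMP},
\begin{equation}\label{MATCH}
|g_\eps-\bar g_\eps|\le C\min(1,1/\bar g_\eps)
\quad\text{wherever }g_\eps\ge0.
\end{equation}
Thus $g_\eps(t)\le C(1+t^{-a})$ for all $t$. Also, $g_\eps$ cannot
vanish where $\bar g_\eps$ is large, so for small $\eps$ it is positive
on a fixed interval $(0,t_1]$. Convexity now gives
\[
|g_\eps'(t)|\le C(t^{-1-a}+1),\qquad |g_\eps(t)|\le C(t^{-a}+t).
\]
Every sequence $\eps\to0^\pm$ therefore has a subsequence along which
$g_\eps$ converges locally uniformly. By convexity, the derivatives then
converge almost everywhere.

Divide~(\ref{EXP}), taken at time $t_\eps t$, by $|\eps|$. The term
$|f'|/|\eps|=|g_\eps'(t)|/(t_\eps|\eps|^{1/2})$ tends to $0$. As
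$(yz)^{-1-a}$ is integrable on $\Delta_t$, dominated convergence applies
to the double integral. With~(\ref{MATCH}), this shows that the limit
solves~(\ref{BETA}).

\emph{Uniqueness.} By convexity, any solution has derivative
$O(t^{-1-a})$ near $0$, so the integrals below converge. Let $D$ and $S$
be the difference and the sum of two solutions. Then $Q(D,S)=DS/2$ and
$D(0+)=0$. Suppose that
\[
t_*=\sup\{t\ge0:D=0\text{ on }(0,t]\}
\]
is finite. There are $t>t_*$, arbitrarily close to $t_*$, such that
$|D(t)|=\max_{(0,t]}|D|>0$. Exchanging the two solutions if necessary,
assume $D(t)>0$. By~(\ref{DEFQ}),
\[
\tfrac12D(t)S(t)\le-D(t)\int_0^{t_*}|S'(t-y)|\,dy
=D(t)\bigl(S(t)-S(t-t_*)\bigr).
\]
Hence $S(t-t_*)\le S(t)/2\le S(t-t_*)/2$. This is impossible for $t$
close to $t_*$, because $S(0+)=\infty$. Uniqueness follows, and with it
the convergence of the whole family.

\emph{Limits at infinity.} If a solution $g$ is bounded below, then
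$tg'(t)\to0$ by convexity, and $Q(g,g)(t)\to0$ by~(\ref{QUP}). Thus
$g(\infty)^2/2\pm1=0$. This cannot hold for $g_+$. Since $g_-\ge0$, it
gives $g_-(\infty)=\sqrt2$.
\end{proof}

\subsection{Ergodicity}

Let $\rho<\rho_c$. Recall that $r=A(\infty)<1$. The expansion
in~(\ref{EXP}) gives $1-r\sim\sqrt{2|\eps|}$ as $\rho\uparrow\rho_c$.
Put $v=r-A$ and $\varphi_1=-\varphi'(r)=\rho/r$, and write
\[
m=\varphi(r)+\varphi_1v+n,\qquad 0\le n\le Cv^2.
\]
Since $r\varphi(r)=\rho\psi(r)$ and $\varphi(r)+\rho/d=\varphi_1$,
equation~(\ref{VOLT}) becomes
\begin{equation}\label{VV}
\varphi_1v=|v'|+|v'|\star(\varphi_1v+n).
\end{equation}
For $\theta>0$, define
\[
y_T(\theta)=\theta\int_0^Te^{\theta t}v(t)\,dt,\qquad
N_T(\theta)=\theta\int_0^Te^{\theta t}n(t)\,dt,
\]
and omit $T$ when it is infinite. We have
$\int_0^Te^{\theta t}|v'(t)|dt\le r+y_T$, with equality for $T=\infty$.
Integrating~(\ref{VV}) against $\theta e^{\theta t}$ over $[0,T]$ gives
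\begin{equation}\label{WW}
W(y_T)\le\theta+N_T,\qquad\text{where }
W(y)=\varphi_1\frac{y(1-r-y)}{r+y}.
\end{equation}
Equality holds if $T=\infty$ and $y(\theta)<\infty$. The function $W$
has positive derivative on $[0,y_*)$, where $y_*=\sqrt r-r$, and
decreases afterwards. Its maximum is $W_*=\varphi_1(1-\sqrt r)^2$.

\paragraph{(a) The decay rate of $v$.}
Let $\kappa$ denote, for the moment, the supremum of the $\theta$ such
that $y(\theta)<\infty$. Fix $\alpha>0$ with $\alpha y_*<W_*/2$. Since
$n=o(v)$ at infinity, there is a constant $C'$ such that
$N_T\le\alpha y_T+C'\theta$ for all $T$ and all $\theta\le1$. For small
$\theta$, (\ref{WW}) then excludes $y_T=y_*$. By continuity in $T$,
$y(\theta)\le y_*$, so that $\kappa>0$.

For $\theta<\kappa$, the quantity $W(y(\theta))=\theta+N(\theta)$ is
strictly increasing in $\theta$. This forces $y(\theta)<y_*$ and
$\kappa\le W_*$. Hence $y(\kappa)\le y_*$ and, as $v$ decreases,
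\begin{equation}\label{VB}
v(t)\le\frac{y_*}{e^{\kappa t}-1}.
\end{equation}
In particular, $N$ is analytic on $(0,2\kappa)$. By the
Pringsheim--Landau theorem~\cite[chapter II]{WID}, the Laplace transform
of a non-negative function is singular at its abscissa of convergence.
If we had $\kappa+N(\kappa)<W_*$, then $y=W^{-1}(\theta+N)$ would be
analytic at $\kappa$. Therefore
\begin{equation}\label{GAP}
\kappa+N(\kappa)=\varphi_1(1-\sqrt r)^2.
\end{equation}

\paragraph{(b) This rate is the spectral gap.}
Let $\kappa'=-\lim t^{-1}\log q(t)$, which exists by complete
monotonicity. On $(-\kappa,\infty)$, the function $[A](s)=r-sv^*(s)$ is
analytic and at most $\sqrt r$. So (\ref{LAP}) and the
Pringsheim--Landau theorem give $\kappa\le\kappa'$.

Consider the chain killed at $\tau$. By irreducibility, its return
probability to any given state at time $t$ is $O(p'(t+2))$. The spectrum
of minus its generator thus lies in $[\kappa',\infty)$. Its Dirichlet
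form agrees with that of $G$ on the functions vanishing at $o$, a
subspace of codimension one. By the min--max principle, the gap of $G$
is at least $\kappa'$.

Finally, $m$ is the return probability of $G$ to $o$, and
$m-m(\infty)\ge\varphi_1v$. So the gap is at most $\kappa$, and the
three rates coincide.

\paragraph{(c) Asymptotics.}
Put $K_\eps=\kappa t_\eps$ and $R_\eps(t)=|\eps|^{-1/2}v(t_\eps t)$. By
lemma~\ref{SCAL}, $R_\eps\to R=g_--\sqrt2$, and $R(\infty)=0$. The same
lemma and~(\ref{VB}) give
\begin{equation}\label{RB}
R_\eps(t)\le Ct^{-a}\quad(t\le1),\qquad
R_\eps(t)\le\frac{C}{e^{K_\eps t}-1}\quad(t>0).
\end{equation}
As $R$ is positive near $0$, $K_\eps$ is bounded. Hence
$\kappa=o(|\eps|)$, because $2a<1$. By Taylor's formula,
$n(t_\eps t)=\frac12\rho_c|\eps|R_\eps(t)^2\vartheta_\eps(t)$, where
$\vartheta_\eps$ is uniformly bounded and tends to $1$ pointwise. The
right-hand side of~(\ref{GAP}) is asymptotic to $\rho_c|\eps|/2$, so
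\begin{equation}\label{ONE}
K_\eps\int_0^\infty e^{K_\eps t}R_\eps(t)^2\vartheta_\eps(t)\,dt\to1.
\end{equation}

Suppose that $K_\eps\to0$ along a subsequence. The interval $(0,1)$
contributes $O(K_\eps)$ to~(\ref{ONE}). The rest is at most
$C\int_{K_\eps}^\infty e^xR_\eps(x/K_\eps)^2dx$. This last integrand is
at most $Ce^x\min\bigl(1,(e^x-1)^{-2}\bigr)$. It tends to $0$ pointwise,
because $R_\eps$ decreases and $R(\infty)=0$. This
contradicts~(\ref{ONE}).

Every limit point $K$ of $K_\eps$ is thus positive. By (\ref{RB}) and
dominated convergence, it satisfies
\begin{equation}\label{DEFK}
K\int_0^\infty e^{Kt}\bigl(g_-(t)-\sqrt2\bigr)^2dt=1.
\end{equation}
By monotonicity, this equation has only one solution. Point (B) is
proved. \qed

\subsection{Transience}

Lemma~\ref{SCAL} describes times of order $t_\eps$, whereas $\ell$ is a
limit at infinite time. The next inequality allows the two limits to be
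exchanged.

\begin{lemma}\label{MOM}
For every $\rho>0$, we have $\chi\rho\,\EE[\tau;\tau<\infty]\le1$.
\end{lemma}

\begin{proof}
Let $I(t)=\int_0^t\bigl(m(t-y)-m(t)\bigr)dp(y)$. The first equation
of~(\ref{REN}) reads $qm=p'+I$, so $I\le qm$. Differentiating the
second, we get
\[
\frac{A'(t)}\rho=q(t)u(t)-\int_0^t\bigl(u(t-y)-u(t)\bigr)dp(y).
\]
The last integral vanishes for $d=\infty$. For finite $d$, the
inequality $x-1\le(x^d-1)/d$ shows that it is at most
$uI/(dm)\le qu/d$. In both cases, $A'\ge\chi\rho\,qu$, and so
$|m'|=A'm/u\ge\chi\rho\,qm$. By convexity of $m$,
\[
q(t)m(t)\ge I(t)\ge|m'(t)|\int_0^ty\,dp(y)
\ge\chi\rho\,q(t)m(t)\int_0^ty\,dp(y).
\]
It remains to divide by $q(t)m(t)$ and let $t\to\infty$.
\end{proof}

For $\rho>\rho_c$ we have $A(\infty)=d$, so $\EE\tau=\infty$
by~(\ref{LAP}). The lemma then gives $\ell<1$, which recovers the known
classification.

For $\eps>0$ and $s>0$, put
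\[
J_\eps(s)=\frac{\chi^2t_\eps}{\sqrt\eps}
\Bigl(\rho\bigl(1-\EE e^{-s\tau/t_\eps}\bigr)-\frac{s}{\chi t_\eps}\Bigr),
\qquad\text{so that}\quad
J_\eps(0+)=\frac{\chi^2\rho\,t_\eps}{\sqrt\eps}(1-\ell).
\]
This function is concave, and it is non-increasing by lemma~\ref{MOM}.
Hence, for $0<s<1$,
\begin{equation}\label{SAND}
J_\eps(s)\le J_\eps(0+)\le\frac{J_\eps(s)-sJ_\eps(1)}{1-s}.
\end{equation}
By (\ref{LAP}), lemma~\ref{SCAL} and dominated convergence, as
$\eps\to0$,
\[
J_\eps(s)=\frac{-\chi\,s[g_\eps](s)}{\psi\bigl(1-\sqrt\eps\,[g_\eps](s)\bigr)}
\longrightarrow J(s)=-s[g_+](s).
\]
Since $g_+$ is convex and non-increasing, the limit
\begin{equation}\label{DEFB}
B=-\lim_{t\to\infty}g_+(t)/t
\end{equation}
exists and is finite, and $J(0+)=B$. Letting $\eps\to0$ and then $s\to0$
in~(\ref{SAND}), we obtain $J_\eps(0+)\to B$. Finally,
$g_+(\infty)=-\infty$ implies $J(s)>0$ for small $s$, and so
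$B\ge J(s)>0$. This proves (C) and completes the proof of
theorem~\ref{TH}. \qed

\paragraph{Subsidiary comments}
Equation~(\ref{BETA}) does not involve $d$, which is why $B$ and $K$ are
universal. We have no closed form for $B$, $K$ or $t_0$. For finite $d$,
$u=\chi+f/d$, so point (A) and lemma~\ref{SCAL} also prove the critical
decay and the first scaling law predicted for~(\ref{MCT}).

\section{Scaling of the height in the transient case}\label{HEIGHT}

Let $d=\infty$ and $\rho>e^{-1}$, and let $H(t)$ be the height of
$G(t)$. According to~\cite[theorem 4.2]{FKL}, $H(t)/t\to\delta$ almost
surely, where $\delta$ is determined by the condition that
$s\mapsto s/\delta+\log(\rho q^*(s))$ and its derivative have a common
positive zero. Since $\rho q^*=[A]$ is log-convex, this means that
\begin{equation}\label{DELTA}
\frac1\delta=\max_{s>0}\frac{-\log[A](s)}{s}.
\end{equation}

\begin{theorem}
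The maximum $L=\max_{s>0}g_+^*(s)$ exists and is positive. As
$\rho\downarrow e^{-1}$,
\[
\delta\sim\frac{(e\rho-1)^{\gamma-1}}{L\,t_0}.
\]
\end{theorem}

\begin{proof}
The function $g_+^*$ is negative near $0$ and asymptotic to
$\Gamma(1-a)s^{a-1}$ at infinity. It thus attains a positive maximum $L$
at some $s_0$, and it is less than $L/2$ at two points $s_1<s_0<s_2$.

The concave functions
$\Phi_\eps=-\eps^{-1/2}\log\bigl(1-\sqrt\eps\,[g_\eps]\bigr)$ converge
to $[g_+]$ pointwise, hence locally uniformly. The set
$\{s:\Phi_\eps(s)\ge Ls/2\}$ is an interval. For small $\eps$, it
contains $s_0$ but neither $s_1$ nor $s_2$. So the maximum of
$\Phi_\eps(s)/s$ is attained in $[s_1,s_2]$ and tends to $L$.
By~(\ref{DELTA}), this maximum equals $1/(\delta t_\eps\sqrt\eps)$.
\end{proof}

\section{Extension to the unrooted case}\label{UNROOTED}

Let $d<\infty$, $\beta=\rho/d$ and $\beta_c=\rho_c/d$. The \emph{uniform
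model} of~\cite{PUH1} lives on the homogeneous tree of degree $d+1$ and
evolves as follows.
\begin{itemize}
\item A vacant site becomes occupied at rate $\beta$ times its number of
occupied neighbours.
\item An occupied site with at most one occupied neighbour becomes
vacant at rate $1$.
\end{itemize}
Start from a single site, and let $\sigma(\beta)$ be the probability
that the occupied set is never empty. We write $\ell(\beta)$ for the
value of $\ell$ in the rooted model with $\rho=d\beta$.

\begin{theorem}\label{UNI}
For every $\beta>\beta_c$,
\[
\frac1\beta\int_{\beta_c}^\beta\bigl(1-\ell(b)\bigr)db
\le\sigma(\beta)\le
8(d+1)\Bigl(\frac\beta{\beta_c}-1\Bigr)\bigl(1-\ell(\beta)\bigr).
\]
Consequently, for $\beta-\beta_c$ small and positive,
\[
c(\beta-\beta_c)^{1+\gamma}\le\sigma(\beta)\le C(\beta-\beta_c)^{1+\gamma}.
\]
\end{theorem}

\paragraph{Remark}
This determines the exponent and the order of magnitude. We do not prove
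that $\sigma(\beta)/(\beta-\beta_c)^{1+\gamma}$ converges.

\begin{proof}
As in~\cite{PUH1,PUH2}, we follow the \emph{shape} of the occupied set,
that is, its isomorphism class. For a non-empty shape $S$, let
\[
\nu(S)=\frac{d+1}{|\Aut S|}\prod_{x\in S}\frac{d!}{(d+1-\deg x)!}.
\]
The shape chain satisfies detailed balance for the weights
$\nu(S)\beta^{|S|}$, and it is killed at rate $1$ from the singleton.
Fix a site $O$. There are $\nu(S)|\Aut S|$ embeddings of $S$ that send a
given vertex to $O$. So, for every isomorphism invariant $F\ge0$,
\begin{equation}\label{MTP}
\sum_S\nu(S)\sum_{x\in S}F(S,x)=\sum_{T\ni O}F(T,O),
\end{equation}
where $T$ runs over finite subtrees. We identify the states of $G$ with
the subtrees that contain $O$ and avoid one fixed neighbour of $O$.

\textbf{(i) The lower bound.} Call $x$ a leaf of $S$ if $\deg x\le1$.
For finitely supported functions $F$ of the shape with $F(\emptyset)=1$,
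put
\[
D_b(F)=\sum_S\nu(S)\,b^{|S|}\sum_{x\text{ leaf of }S}
\bigl(F(S)-F(S\setminus x)\bigr)^2.
\]
By the Dirichlet principle~\cite[chapter 2]{LP}, $\inf_FD_\beta(F)$ is
the effective conductance from $\emptyset$ to infinity, which equals
$\beta\sigma(\beta)$. By~(\ref{MTP}),
\[
\frac{\partial D_b(F)}{\partial b}=\sum_{T\ni O}b^{|T|-1}
\sum_{x\text{ leaf of }T}\bigl(F(T)-F(T\setminus x)\bigr)^2.
\]
Keep only the $T$ that are states of $G$, and drop the term $x=O$ unless
$T=\{O\}$. What remains is the energy of $F$ for the chain $G$ sent to
$\emptyset$ at time $\tau$. By the same principle, it is at least
$1-\ell(b)$. Integrating in $b$ gives the lower bound.

\textbf{(ii) A formula for $\sigma$.} Call a vertex of $G$ other than
the root \emph{immortal} if it is never deleted, and call the root
immortal if $\tau=\infty$. Ancestors of immortal vertices are immortal.
For a state $T$ of $G$, let $T_1,\ldots,T_d$ be the subtrees in the
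slots of the root, and let $U(T)$ be the number of empty ones. For $G$
started from $T$, put
\[
h(T)=\PP_T\{\tau<\infty\},\qquad \bar h(T)=\prod_{i=1}^dh(T_i),\qquad
k=\bar h-h,
\]
with $h(\emptyset)=1$. Thus $k(T)$ is the probability that the root is
the only immortal vertex of $T$. Let $j(T)$ be the probability that the
immortal vertices of $T$ form a non-empty path starting at the root.
With $j(\emptyset)=0$,
\begin{equation}\label{JREC}
j(T)=k(T)+\sum_{i=1}^dj(T_i)\prod_{l\ne i}h(T_l).
\end{equation}
Let $\zeta(T)$ be the extinction probability of the uniform model
started from $T$. Finally, write $\br F=\sum_T\beta^{|T|-1}F(T)$, the
sum being over the states of $G$.

In the uniform model, an edge with both ends occupied splits the
configuration into two rooted trees. These evolve as independent copies
of $G$ until one of them has a $\mu$-event. Since $h\le\ell$ on
non-empty trees, the edge is \emph{permanent}, meaning that both ends
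stay occupied forever, with probability at least $(1-\ell)^2$. By
L\'evy's zero-one law, survival is almost surely equivalent to the
appearance of a permanent edge.

Suppose that a new edge appears at a vertex $x$, and let $T$ be the
previous configuration rooted at $x$. This edge is the first permanent
one with probability $(1-\ell)k(T)$. Moreover, $\zeta(S)$ is the mean
time spent as a singleton when starting from $S$. By reversibility, the
mean time spent in $S$ when starting from a singleton is
$\nu(S)\beta^{|S|-1}\zeta(S)$. Summing over all births and
using~(\ref{MTP}), we obtain
\[
\sigma=(d+1)\beta(1-\ell)\br{k\zeta}.
\]

Now run both models from $T$ with the same Poisson clocks. Suppose that,
for $G$, some vertex has two immortal children in $T$. In the uniform
model, as long as these three vertices are present, the parent has two
occupied neighbours, and the subtrees of the two children evolve as in
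$G$. So none of the three is ever removed. Hence $\zeta\le h+j$, and
\begin{equation}\label{SIG}
\sigma\le(d+1)\beta(1-\ell)\bigl(\br{kh}+\br{kj}\bigr).
\end{equation}

\textbf{(iii) The upper bound.} Put $\alpha=1/\beta_c-1/\beta$. The
quantity $h(T)$ is the mean time spent at $o$ before $\tau$, starting
from $T$. Reversibility and regeneration at the $\mu$-events give, for
$F\ge0$,
\begin{equation}\label{OCC}
\br{hF}=\EE\int_0^\tau F(G(t))\,dt=(1-\ell)\int_0^\infty\EE F(G(t))\,dt.
\end{equation}
In particular, $\br{h^2}=\EE[\tau;\tau<\infty]$. By lemma~\ref{MOM}, the
number $Y=1+\beta\br{h^2}$ satisfies
\[
Y\le1/\chi\le2,\qquad d\,Y^{d-1}\le1/\beta_c.
\]

By~(\ref{OCC}), $\beta(1-\ell)\br{hU\bar h}$ is the probability that the
first immortal child of the root is born before $\tau$. Such a child
almost surely appears at some time, so this probability is $1-\ell$.
Also, $\br{U\bar h^2}=d\,Y^{d-1}$, by summing over each slot separately.
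Therefore
\begin{equation}\label{UK}
\br{U\bar hk}=d\,Y^{d-1}-1/\beta\le\alpha.
\end{equation}

To remove the factor $U$, let $T^i$ be the tree $T$ with slot $i$
emptied. We claim that
\begin{equation}\label{SUB}
k(T)\le\sum_{i=1}^dh(T_i)\,k(T^i).
\end{equation}
Let $\tau_1,\ldots,\tau_d$ be the deletion times of the initial children
of the root, with $\tau_i=0$ for an empty slot. Condition on these
times, all finite, and choose $i$ with $\tau_i$ minimal. During
$[0,\tau_i)$, another slot is occupied. After $\tau_i$, the coupling by
common clocks, which preserves inclusion, shows that slot $i$ would only
be larger had it been empty at time $0$ instead of at time $\tau_i$. So
replacing $\tau_i$ by $0$ does not decrease the conditional probability
that the root is immortal. Bounding by the sum over all $i$ and taking
expectations gives~(\ref{SUB}). From (\ref{SUB}) and~(\ref{UK}),
\[
\br{kh}\le\br{k\bar h}\le Y\br{U\bar hk}\le2\alpha.
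\]

Next, $j(T)\le h(T_1)+h(T_2)$. The integral
$\int_0^\infty\EE h(G(t)_1)\,dt$ is the mean time until slot $1$
receives an immortal vertex, namely
\[
\sum_{n\ge0}\ell^n\bigl(\beta^{-1}+\EE[\tau;\tau<\infty]\bigr)
=\frac{Y}{\beta(1-\ell)}.
\]
So $\br{hj}\le4/\beta$ by~(\ref{OCC}). Multiplying~(\ref{JREC}) by
$\bar h$ and summing gives
$\br{\bar hj}=\br{\bar hk}+d\beta Y^{d-1}\br{hj}$. Hence
\[
\br{kj}=\br{\bar hj}-\br{hj}
\le2\alpha+\Bigl(\frac\beta{\beta_c}-1\Bigr)\frac4\beta=6\alpha.
\]
Inserting these estimates in~(\ref{SIG}) gives the upper bound. The last
assertion of the theorem follows from theorem~\ref{TH}(C).
\end{proof}

\end{document}
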